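\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\def\vol{\mathrm{vol}}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\tE{\tilde E}
\def\na{\nabla}
\def\si{\sigma}
\def\ka{\kappa}
\def\om{\omega}
\def\Om{\Omega}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\begin{center}
{\large\bf Corrected topological terms in all even dimensions,\\
with and without boundary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm

\begin{quotation}
\noindent
\textbf{Abstract.}
We give an explicit formula, valid in every even dimension, for a total
derivative which makes the conformal transformation of the Euler density
linear. It comes from a Poisson equation in one more dimension, whose source
is the AdS Chern--Simons Lagrangian. For an arbitrary metric we also find the
conformal invariants by which the corrected density differs from the
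$Q$-curvature, and a local Lagrangian which generates the total derivative.
On a manifold with boundary we construct a boundary density which also
transforms linearly and completes the integral to the Euler number. This
extends the Chang--Qing formula from four to all even dimensions.
\end{quotation}

\section{Introduction}

The trace anomaly in dimension $D=2n$ contains the Euler density
\begin{equation}
E_{2n}=\frac1{2^n}\,\delta^{\mu_1\dots\mu_{2n}}_{\nu_1\dots\nu_{2n}}\,
R^{\nu_1\nu_2}{}_{\mu_1\mu_2}\cdots R^{\nu_{2n-1}\nu_{2n}}{}_{\mu_{2n-1}\mu_{2n}}\,,
\label{E}
\end{equation}
where $\delta$ is the determinant of Kronecker symbols. The anomaly is easy
to integrate once $E_{2n}$ is replaced by a density which transforms linearly
under $g_{\mu\nu}=e^{2\si}\bar g_{\mu\nu}$. In $D=2$ no replacement is needed
\cite{Pol}, and in $D=4$ one uses $E_4-\frac23\Box R$ \cite{Rie}.

Ferreira, Shapiro and Teixeira \cite{FST} made two conjectures for general
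$n$. The first is that $E_{2n}$, multiplied by a suitable scalar, gives a
conformal action in $D=2n-1$. This holds trivially, because (\ref{E})
antisymmetrizes $2n$ indices and vanishes in that dimension. The second is
that there is a local vector $\chi^\mu_{2n}$ for which
$\tE_{2n}=E_{2n}+\na_\mu\chi^\mu_{2n}$ satisfies
\begin{equation}
\sqrt g\,\tE_{2n}=\sqrt{\bar g}\,\big(\bar{\tE}_{2n}+c\,\bar\Delta_{2n}\si\big)\,,
\label{lin}
\end{equation}
with a constant $c$ and a conformal operator $\Delta_{2n}=\Box^n+\dots$.

The existence of $\chi^\mu_{2n}$ follows from known results. Branson's
$Q$-curvature transforms linearly \cite{Bra}, and Alexakis' proof \cite{Ale}
of the Deser--Schwimmer conjecture \cite{DS} splits it into a multiple of
$E_{2n}$, a conformal invariant and a divergence. That theorem gives no
formula for the last two pieces. Explicit results cover conformally flat
metrics \cite{Ans} and $D=6$ \cite{FS}, and in $D=8$ the $Q$-curvature has
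been related to a basis of conformal invariants \cite{BR}. In general
dimension, the closest result is due to Case, Khaitan, Lin, Tyrrell and Yuan
\cite{C1}, who found an explicit Gauss--Bonnet formula with conformal
invariants for \emph{Einstein} metrics. They later extended it to minimal
submanifolds of Einstein spaces \cite{C2}. A part of the holographic anomaly
was obtained in all dimensions in \cite{ABMO}.

Less is known in the presence of a boundary, where Alexakis' theorem does not
apply. In $D=4$, Chang and Qing \cite{CQ} wrote the Gauss--Bonnet formula in
terms of linearly transforming bulk and boundary densities. Higher-dimensional
boundary curvatures and operators were constructed in \cite{GW,GP,CL}, but we
know of no formula relating them to the Euler number of a general manifold
with boundary in $D\geq6$.

Here we obtain, for every $n$ and every metric, explicit expressions for
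$\chi^\mu_{2n}$, for the conformal invariant in Alexakis' decomposition of
$Q$, and for a local action which generates $\na_\mu\chi^\mu_{2n}$. We then
prove the boundary version of (\ref{lin}). We also obtain the decomposition
of the extrinsic $Q$-curvature of submanifolds, which was proved in dimensions
two and four and conjectured in general in \cite{CGKTW}. Alexakis' theorem is
not used.

The method combines two known ideas. The $Q$-curvature is the obstruction to
solving a Poisson equation with constant source in $D+1$ dimensions
\cite{FGQ}, and the holographic anomaly of Chern--Simons gravity is the Euler
density \cite{BST}. We take the Chern--Simons Lagrangian as the source, and
evaluate it on the Einstein metric rather than on a solution of its own field
equations.

Sect.~2 derives the basic identity for this Lagrangian. Sect.~3 constructs
$\tE_{2n}$ and finds its conformal transformation. The local action is
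obtained in Sect.~4 and the boundary term in Sect.~5. The results are
collected as theorems in Sect.~6 and discussed in Sect.~7. The Appendix works
out examples.

\section{Euler density from one dimension higher}

Let $D=2n+m$ with $m\geq0$. The case of interest is $m=0$, and positive $m$
will serve in Sect.~4. We use Euclidean notation, with $R>0$ on spheres. The
local formulas hold in any signature. Consider the $(D+1)$-dimensional metric
\begin{equation}
G=dy^2+h\,,\qquad h=z^{-1}g(z)\,,\qquad
g(z)=g+zg_1+z^2g_2+\dots\,,\qquad z=r^2=e^{2y}\,.
\label{G}
\end{equation}
In this section the symmetric tensors $g_k$ are arbitrary. Hats refer to $G$,
a dot is $\partial_y$ and a prime is $\partial_z$. We write $[f]_k$ for the
coefficient of $z^k$ in $f$, and set $v=\sqrt{\det g(z)/\det g}$. Since
$\sqrt G=r^{-D}v\sqrt g$, a vector whose components are series in $z$ obeys
\begin{equation}
[\,v\,\hat\na\!\cdot\!V\,]_n=-m\,[\,vV^y\,]_n+\na_\mu[\,vV^\mu\,]_n\,.
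\label{div}
\end{equation}

It is convenient to use forms with values in the exterior algebra generated
by $\theta_a$, where $a$ is an orthonormal frame index. The two factors are
multiplied separately, so elements of types $(p,q)$ and $(p',q')$ commute up
to the sign $(-1)^{pp'+qq'}$. Put
\[
e=e^a\otimes\theta_a\,,\qquad \om=\om^{ab}\otimes\theta_a\theta_b\,,\qquad
\Om=\tfrac12R^{ab}{}_{cd}\,e^ce^d\otimes\theta_a\theta_b\,.
\]
The covariant exterior derivative satisfies $\cD e=\cD\Om=0$. For $X$ of type
$(p,p)$, let $\la X\ra$ be the contraction of its coefficients with
$\delta^{a_1\dots a_p}_{b_1\dots b_p}$. Thus $\la\Om^n\ra=E_{2n}$. In
dimension $q$, let $\epsilon$ take the coefficient of
$\theta_1\cdots\theta_q$. Then
\begin{equation}
\la Xe^j\ra=\frac{(q-p)!}{(q-p-j)!}\,\la X\ra\,,\qquad
\epsilon(Xe^{q-p})=(q-p)!\,\la X\ra\,\vol\,.
\label{tr}
\end{equation}

For any $K$ of type $(1,1)$ and any variation $\delta$ of $e$ and $K$, define
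\[
A=A_{s,t}=\Om-s^2K^2+t^2e^2\,,\qquad
Z=Z_{s,t}=A^{n-1}\delta K+(n-1)A^{n-2}\,\delta\om\,\cD K\,.
\]
We have $\delta A=\cD\delta\om-2s^2K\delta K+2t^2e\,\delta e$. Since $\cD K$
anticommutes with $K$, we also have
$\cD(KA^{n-2})=\cD K\,\partial_s(sA^{n-2})$. These two relations give
\begin{align}
t^m\,\delta\big(A^{n-1}Ke^{m+1}\big)
={}&\partial_t\big(t^{m+1}A^{n-1}\big)Ke^m\delta e+t^m\,\partial_s(sZ)\,e^{m+1}
\nonumber\\
&+(n-1)\,t^m\,\cD\big(\delta\om\,KA^{n-2}e^{m+1}\big)\,.
\label{var}
\end{align}

Now let $e$, $\om$, $\Om$ belong to $h$. Take $K=K^a{}_be^b\otimes\theta_a$,
where $K^a{}_b$ is the extrinsic curvature
$\frac12h^{-1}\dot h=-1+zg(z)^{-1}g'(z)$, and transport the frame by
$\dot e=K$. Then $\hat\om^{ab}=\om^{ab}$, $\hat\om^{ay}=K^a$ and
$\dot\om=-2\na^aK^b{}_c\,e^c\otimes\theta_a\theta_b$. With
$\tau=dy\otimes\theta_y$ we have $\hat e=e+\tau$, and the structure equations
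give
\begin{equation}
\hat\Om_t\equiv\hat\Om+t^2\hat e^2
=A_{1,t}+dy\,\dot\om-2\theta_y\cD K+2\tau\,(t^2e-\dot K)\,.
\label{GC}
\end{equation}
Let $e_0$, $\Om_0$ belong to $g$, and let
$p=(g_1)^a{}_b\,e_0^b\otimes\theta_a$. For small $r$,
\begin{gather}
re=e_0+\tfrac z2\,p+O(z^2)\,,\qquad
rK=-e_0+\tfrac z2\,p+O(z^2)\,,\qquad
r\dot K=e_0+\tfrac z2\,p+O(z^2)\,,
\nonumber\\
\dot\om=O(z)\,,\qquad \cD K=\cD(K+e)=O(r)\,.
\label{asy}
\end{gather}
It follows that $F=\hat\Om+\hat e^2$ is $O(z)$ in the norm of $G$.

The Lagrangian we need is
\begin{equation}
\cL=(m+1)\int_0^1dt\;t^m\,\la\hat\Om_t^{\,n}\ra\,.
\label{L}
\end{equation}
For $m=0$ this is AdS Chern--Simons gravity \cite{Cham}, and for $m>0$ it is
the Lovelock Lagrangian of \cite{CTZ}. By (\ref{tr}),
$m!\,\cL\,\vol_G=\int_0^1 t^m\epsilon(\hat\Om_t^{\,n}\hat e^{m+1})\,dt$.
Insert (\ref{GC}) and collect the terms proportional to $\tau$. Those without
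$Z$ form the derivative $\partial_t(t^{m+1}A_{1,t}^n)e^m$, so that
\begin{equation}
m!\,\cL\,\vol_h=\epsilon\big(A_{1,1}^ne^m\big)
-2n\int_0^1dt\;t^m\,\epsilon\big(Z_{1,t}\,e^{m+1}\big)\,,
\label{Lsplit}
\end{equation}
where $Z$ is taken with $\delta=\partial_y$.

Introduce a scalar and a tangential vector by
\begin{align}
B&=2n(m+1)\int_0^1\!ds\int_0^s\!dt\;t^m\,\la A^{n-1}K\ra\,,
\label{B}\\
\xi^\mu&=2n(n-1)(m+1)\int_0^1\!ds\int_0^s\!dt\;t^m\,
\la dx^\mu\,\dot\om\,KA^{n-2}\ra\,.
\label{xi}
\end{align}
For $m=0$, $B$ is the boundary term of \cite{MOTZ}. Take $\delta=\partial_y$
in (\ref{var}), apply $2n\,\epsilon$, integrate over $0\leq t\leq s\leq1$ and
add (\ref{Lsplit}). The terms with $Z_{1,t}$ cancel, and we are left with
\[
\cL+\hat\na\!\cdot\!(B\,\partial_y-\xi)=\la A_{1,1}^n\ra
+2n\int_0^1ds\;s^{m+1}\,\la A_{s,s}^{n-1}K^2-Z_{s,s}\,e\ra\,.
\]
By (\ref{asy}), up to forms of order $z$,
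\[
A_{s,s}=\Om_0+2s^2e_0p\,,\qquad K^2-\dot Ke=-2e_0p\,,\qquad
\dot\om\,\cD K\,e=0\,.
\]
Passing from contractions in the frame $e$ to those in $e_0$ produces a factor
$z^n$. The right-hand side therefore begins with $z^n$ times
\[
\la(\Om_0+2e_0p)^n\ra-\int_0^1ds\;s^m\,\partial_s\la(\Om_0+2s^2e_0p)^n\ra\,.
\]
Expanding the powers, we obtain the basic identity
\begin{gather}
\cL+\hat\na\!\cdot\!(B\,\partial_y-\xi)
=z^n\big(E_{2n}(g)+mH\big)+O(z^{n+1})\,,
\label{key}\\
H=\sum_{k=1}^n\binom nk\frac{\la\Om_0^{n-k}(2e_0p)^k\ra}{m+2k}\,.
\nonumber
\end{gather}
No field equation has been used.

\section{Conformal transformation of the corrected term}

We now fix the $g_k$ by the Einstein equations for $G$. Their tangential part
is
\begin{equation}
z\big[2g''-2g'g^{-1}g'+\tr(g^{-1}g')\,g'\big]-(D-2)\,g'-\tr(g^{-1}g')\,g
={\rm Ric}(g)\,,
\label{FG}
\end{equation}
where $g$ stands for $g(z)$. At order $z^{k-1}$ the new coefficient enters as
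$k[(2k-D)g_k-(\tr g_k)g]$. For $D\geq2n$ this determines
$g_1,\dots,g_{n-1}$ and $\tr g_n$. They are contractions of the curvature and
its derivatives, with coefficients rational in $D$ and regular for $D\geq2n$.
For $D>2n$ the trace-free part of $g_n$ is determined too, while for $D=2n$
we impose only the trace of (\ref{FG}) at order $z^{n-1}$. This difference is
immaterial. The tensor $g_k$ carries $2k$ derivatives, so a scalar with $2n$
derivatives can contain $g_n$ only through its trace, and no higher
coefficient.

We use two facts from Fefferman and Graham \cite{FG}. First, the scalar
curvature of $G$ satisfies $\la F\ra=\hat R+D(D+1)=O(z^{n+1})$. Second, for
$g=e^{2\si}\bar g$ there is a change of coordinates, given by series in
$\bar z$,
\begin{equation}
x=\bar x+O(\bar z)\,,\qquad z=\bar z\,\big(e^{2\si}+O(\bar z)\big)\,,
\label{cov}
\end{equation}
which takes the metric (\ref{G}) built on $\bar g$ into one built on $g$, with
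the correct $g_1,\dots,g_{n-1}$ and $\tr g_n$. So the same $G$ can be used for
both metrics.

In the rest of this section $m=0$. Write
$\hat\Om_t=F-(1-t^2)\hat e^2$ in (\ref{L}), and use (\ref{tr}) together with
$\int_0^1(1-t^2)^jdt=4^j(j!)^2/(2j+1)!$. This gives
\begin{equation}
\cL=\sum_{\ell=0}^n(-4)^{n-\ell}\,\frac{n!\,(n-\ell)!}{\ell!}\,\la F^\ell\ra
=-2n\ka+O(z)\,,\qquad \ka=-\frac{(-4)^n(n!)^2}{2n}\,.
\label{LF}
\end{equation}
For any function $f(x)$,
\begin{equation}
\hat\Box\,y=-2n+O(z)\,,\qquad
\hat\Box(z^kf)=4k(k-n)\,z^kf+O(z^{k+1})\,.
\label{ind}
\end{equation}
Hence there is a unique function $w=y+\sum_{k=1}^{n-1}w_kz^k$ for which
$\cL-\ka\,\hat\Box w=O(z^n)$. Its coefficients are found one after another
from
\begin{equation}
2(k-n)\,[\,v\dot w\,]_k+\na_\mu[\,v\,g^{\mu\nu}(z)\,\partial_\nu w\,]_{k-1}
=\ka^{-1}[\,v\cL\,]_k\,,\qquad 1\leq k\leq n-1\,.
\label{rec}
\end{equation}
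We \emph{define} $\tE_{2n}$ by
\begin{equation}
\cL-\ka\,\hat\Box w=\tE_{2n}\,z^n+O(z^{n+1})\,.
\label{def}
\end{equation}
By (\ref{ind}), adding $O(z^n)$ terms to $w$ does not change $\tE_{2n}$.
Multiply (\ref{def}) by $v$ and take the coefficient of $z^n$. Eqs.
(\ref{key}) and (\ref{div}) then give
\begin{equation}
\tE_{2n}=E_{2n}+\na_\mu\chi^\mu_{2n}\,,\qquad
\chi^\mu_{2n}=[\,v\,\xi^\mu\,]_n
-\ka\,[\,v\,g^{\mu\nu}(z)\,\partial_\nu w\,]_{n-1}\,.
\label{chi}
\end{equation}

The conformal operator is defined in the same way \cite{GZ}. By (\ref{ind}),
any $\varphi(x)$ has an extension $\Phi=\varphi+\Phi_1z+\dots$, unique modulo
$z^n$, such that
\begin{equation}
\hat\Box\Phi=\beta\,z^n\Delta_{2n}\varphi+O(z^{n+1})\,,\qquad
\beta^{-1}=4^{n-1}\big((n-1)!\big)^2\,.
\label{Delta}
\end{equation}
Up to curvature terms $\Phi_k=\Box\Phi_{k-1}/\big(4k(n-k)\big)$, so
$\Delta_{2n}=\Box^n+\dots$. This is the operator of \cite{GJMS}. Eq.
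(\ref{cov}) shows that $\sqrt g\,\Delta_{2n}$ is conformally invariant.
Applying (\ref{div}) to $\Phi\hat\na\Psi-\Psi\hat\na\Phi$, for two extensions
$\Phi$ and $\Psi$, shows that it is self-adjoint.

Let $w$ and $\bar w$ correspond to $g$ and $\bar g$. By (\ref{cov}), their
difference is a series in $\bar z$ which starts with $\si$. The scalar $\cL$
is the same for both, so subtracting the two equations (\ref{def}) yields
\[
-\ka\,\hat\Box(w-\bar w)
=\big(e^{2n\si}\tE_{2n}-\bar{\tE}_{2n}\big)\,\bar z^n+O(\bar z^{n+1})\,.
\]
Thus $w-\bar w$ is the extension $\Phi$ of $\si$. Comparison with
(\ref{Delta}) proves (\ref{lin}), with
\begin{equation}
c=-\ka\beta=(-1)^n\,2n\,.
\label{c}
\end{equation}
As a check, linearize (\ref{lin}) around flat space, where
$\delta R=-2(2n-1)\Box\si$. The coefficient of $\Box^{n-1}R$ in $\tE_{2n}$
must then be $(-1)^{n+1}n/(2n-1)$. This gives the known values $-2/3$ and
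$3/5$ \cite{Ans,FST}.

Next we compare $\tE_{2n}$ with $Q$. Since (\ref{def}) is linear, each term of
(\ref{LF}) can be treated separately. The constant term gives the definition
of $Q$ in \cite{FGQ},
\begin{equation}
-\ka\,\big(2n+\hat\Box w^{(0)}\big)=2n\,Q\,z^n+O(z^{n+1})\,,\qquad
w^{(0)}=y+O(z)\,,
\label{Q}
\end{equation}
normalized so that $Q=(2n-1)!$ on the unit sphere. For $\ell\geq1$ we have
$\la F^\ell\ra=O(z^\ell)$. By (\ref{ind}), the operator
\[
\prod_{k=\ell}^{n-1}\Big(1+\frac{\hat\Box}{4k(n-k)}\Big)
\]
turns $\la F^\ell\ra$ into an $O(z^n)$ series, and it does so by adding the
Laplacian of an $O(z^\ell)$ series. The leading coefficient of the result is
therefore the contribution of $\la F^\ell\ra$ to $\tE_{2n}$. Define
\begin{equation}
W_\ell=\Big[\,\prod_{k=\ell}^{n-1}\big(-\hat\Box-4k(n-k)\big)\,
\la F^\ell\ra\Big]_n\,.
\label{W}
\end{equation}
This is the leading coefficient of a scalar built from $G$, so
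$\sqrt g\,W_\ell$ is conformally invariant by (\ref{cov}). Using
$\prod_{k=\ell}^{n-1}4k(n-k)=4^{n-\ell}(n-1)!\,(n-\ell)!/(\ell-1)!$ and the
coefficients in (\ref{LF}), we find
\begin{equation}
E_{2n}+\na_\mu\chi^\mu_{2n}=2n\,Q+\sum_{\ell=1}^n\frac n\ell\,W_\ell\,.
\label{dec}
\end{equation}
Here $W_1=0$, because $\la F\ra=O(z^{n+1})$.

The ambient metric $\tilde g=-d\varrho^2+\varrho^2G$ has curvature form $F$,
and its Laplacian acts as
$\tilde\Box(\varrho^{-2k}f)=\varrho^{-2k-2}\big(\hat\Box+4k(n-k)\big)f$.
Hence $W_\ell$ is the restriction of
$(-\tilde\Box)^{n-\ell}E_{2\ell}(\tilde g)$ to the original manifold. In the
notation of \cite{C1},
$W_\ell=(-1)^{n-\ell}2^\ell\ell!\,\mathcal P_{\ell,2n}$. For an Einstein
metric $Q$ is constant, and the integral of (\ref{dec}) reproduces Theorem~1.2
of \cite{C1} with the same coefficients.

\section{Local part of the effective action}

We now find a local action whose conformal variation is
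$\na_\mu\chi^\mu_{2n}$, by continuation in the dimension as in \cite{Bra}. For
general $m$, Eqs. (\ref{L}) and (\ref{tr}) give
\[
\cL\big|_{z=0}=(-2)^nn!\,(m+2)(m+4)\cdots(m+2n)
\equiv-\Big(2n+\frac m2\Big)\ka\,,
\]
which extends the definition of $\ka$. Replace (\ref{def}) by
\begin{equation}
\cL-\ka\Big(\hat\Box w+\frac m2\,(\hat\na w)^2\Big)=\tE_{2n}\,z^n+O(z^{n+1})\,,
\qquad w=y+u\,,\quad u=\sum_{k=1}^{n-1}w_kz^k\,.
\label{defm}
\end{equation}
The order $z^0$ cancels. Inside the bracket $w_k$ first appears with the
factor $2k(2k-D)+2km=4k(k-n)$, so $w$ is again unique. Use (\ref{key}),
(\ref{div}) and $2\dot w-(\hat\na w)^2=1-(\hat\na u)^2$. The result is
\begin{gather}
\tE_{2n}=E_{2n}+\na_\mu\chi^\mu_{2n}+m\,\Lambda_{2n}\,,
\label{Em}\\
\Lambda_{2n}=H+\Big[\,v\Big(B+\frac\ka2-\frac\ka2\,(\hat\na u)^2\Big)\Big]_n\,,
\label{Lam}
\end{gather}
with $\chi^\mu_{2n}$ given by the same formula as in (\ref{chi}).

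Let $\si$ have compact support, and put
\[
\Phi=w-\bar w\,,\qquad
\rho=e^{m(w+\bar w)/2}=\bar r^{\,m}\big(e^{m\si/2}+O(\bar z)\big)\,.
\]
The difference of the two equations (\ref{defm}), multiplied by $\rho$, is
\[
-\ka\,\hat\na\!\cdot\!(\rho\,\hat\na\Phi)
=\bar r^{\,D}\Big(e^{m\si/2}\big(e^{2n\si}\tE_{2n}-\bar{\tE}_{2n}\big)
+O(\bar z)\Big)\,.
\]
Multiply by $\sqrt G$ and take the term of order $\bar r^{\,0}$. A
$\bar y$-derivative of a series in $\bar r$ has no such term, and the other
derivatives integrate to zero. Therefore
\[
\int\sqrt{\bar g}\;e^{m\si/2}\big(e^{2n\si}\tE_{2n}-\bar{\tE}_{2n}\big)=0\,.
\]
To first order in $\si$ this says
$\delta_\si\!\int\!\sqrt g\,\tE_{2n}=m\int\!\sqrt g\,\si\tE_{2n}$. The same
relation holds for $E_{2n}$, because
$\delta_\si\,\epsilon(\Om^ne^m)=m\si\,\epsilon(\Om^ne^m)$ up to an exact form.
Subtract the two relations and use (\ref{Em}). For $m>0$ we can divide by $m$
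and get
\begin{equation}
\delta_\si\int\sqrt g\,\Lambda_{2n}
=\int\sqrt g\;\si\,\big(\na_\mu\chi^\mu_{2n}+m\,\Lambda_{2n}\big)\,.
\label{dLam}
\end{equation}

To reach $m=0$, apply (\ref{dLam}) to the product of a $2n$-dimensional
manifold $M$ with a flat $m$-torus of unit volume, with $\si$ a function on
$M$. By construction, $\Lambda_{2n}$ and $\chi^\mu_{2n}$ are sums of curvature
contractions whose coefficients are rational in $m$ and regular for $m\geq0$.
On the product, each contraction is independent of $m$ and its conformal
variation is polynomial in $m$. Both sides of (\ref{dLam}) are thus rational
functions of $m$, and their values at $m=0$ are the corresponding quantities
on $M$. They agree for all positive integers, so (\ref{dLam}) holds at $m=0$.

Consider now an anomaly $aE_{2n}+W$ in $D=2n$, with $\sqrt g\,W$ conformally
invariant. By (\ref{lin}) and (\ref{dLam}), the equation
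$\delta\Gamma/\delta\si=\sqrt g\,(aE_{2n}+W)$ is solved by
\begin{equation}
\Gamma=\int\sqrt{\bar g}\,\Big\{\si\big(a\bar{\tE}_{2n}+\bar W\big)
+(-1)^n\,n\,a\;\si\bar\Delta_{2n}\si\Big\}-a\int\sqrt g\,\Lambda_{2n}\,,
\label{Gam}
\end{equation}
up to a functional of $\bar g$ alone. The covariant non-local form follows
from this by the scheme of \cite{FS}.

\section{Topological term with a boundary}

Let $M$ be a compact Riemannian manifold of dimension $2n$ with boundary
$\Sigma$, and let $\gamma$ be the induced metric. We may assume that $M$ is
oriented, by passing to a double cover if needed. Extend $g$ a little beyond
$\Sigma$, and let $x^\perp$ be the outward distance from $\Sigma$. We truncate
$g(z)$ after order $z^n$ and restrict to $0<r\leq r_0$ with $r_0$ small.

Continue $\Sigma$ into the bulk as a hypersurface
\[
Y:\qquad x^\perp=f(x,z)=\sum_{k=1}^nf_k(x)\,z^k\,,\qquad x\in\Sigma\,,
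\]
which bounds a region $X$ lying over $M$. Let $N$ be its outward unit normal
and $L=\hat\na N$ its extrinsic curvature. In terms of the corresponding
quantities for the smooth metric $r^2G$, marked by $c$,
\[
L=rL^c-N^c(r)\,,\qquad \partial_Nw=N^c(r)+rN^c(u)\,.
\]
Both $r^2G$ and $Y$ are symmetric under $r\to-r$. Hence $L$ and $\partial_Nw$
are odd series in $r$, and in particular they are $O(r)$. The coefficient
$f_k$ first enters $\tr L$ as $2k(2n+1-2k)f_k\,r^{2k-1}$. So $f_1,\dots,f_n$
are fixed locally and uniquely by
\begin{equation}
\tr L=O(r^{2n+1})\,.
\label{min}
\end{equation}
This is the asymptotically minimal extension of \cite{GWi}.

On $Y$ take the Myers boundary term \cite{Myers} of $\cL$,
\begin{equation}
b=2n\int_0^1\!ds\int_0^1\!dt\;\la A_{s,t}^{n-1}L\ra\,,\qquad
A_{s,t}=\Om_Y-s^2L^2+t^2e^2\,,
\label{b}
\end{equation}
where $e$ and $\Om_Y$ now belong to the metric induced on $Y$. It is again an
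odd series in $r$. The Laplacian of $Y$ satisfies
$\Box_Y(r^j\phi)=j(j-2n+1)\,r^j\phi+O(r^{j+2})$ for functions $\phi$ on
$\Sigma$. Therefore the operator
\[
\Pi=\prod_{k=1}^{n-1}\Big(1+\frac{\Box_Y}{(2k-1)(2n-2k)}\Big)
\]
maps odd $O(r)$ series to $O(r^{2n-1})$ series. We define a boundary density
and a boundary operator by
\begin{align}
\Pi\,\big(b+\ka\,\partial_Nw\big)&=r^{2n-1}\,T_{2n-1}+O(r^{2n+1})\,,
\label{T}\\
\Pi\,\partial_N\Phi&=\beta\,r^{2n-1}\,\Delta_{2n-1}\varphi+O(r^{2n+1})\,,
\label{DT}
\end{align}
with $\Phi$ as in (\ref{Delta}). Both are local and carry $2n-1$ derivatives.
Since $f_k$ carries $2k-1$, they do not depend on any coefficient of $g(z)$,
$w$, $\Phi$ or $f$ that has been left undetermined. The term with most normal
derivatives in $\Delta_{2n-1}$ comes from $\Phi_{n-1}$ and equals
$\partial_\perp^{2n-1}$.

The form of $Y$ and the condition (\ref{min}) are preserved by (\ref{cov}).
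So the same $Y$, $b$ and $\Pi$ serve for $g$ and $\bar g$. It follows that
$\sqrt\gamma\,\Delta_{2n-1}$ is conformally invariant. Since $w-\bar w$ is the
extension of $\si$ and $\ka\beta=-c$, it also follows that
\begin{equation}
\sqrt\gamma\;T_{2n-1}
=\sqrt{\bar\gamma}\,\big(\bar T_{2n-1}-c\,\bar\Delta_{2n-1}\si\big)\,.
\label{linT}
\end{equation}

It remains to compute the total integral. For an integrand with an expansion
in integer powers of $r$, let $\Res\int$ be the coefficient of
$\ln(1/\varepsilon)$ in its integral over $\varepsilon\leq r\leq r_0$. If a
form $\Theta$ has such an expansion, the slice $r=\varepsilon$ contributes
only powers of $\varepsilon$ to Stokes' theorem. Hence
$\Res\int_Xd\Theta=\Res\int_Y\Theta$, and exact forms on $Y$ have zero
residue. Eqs. (\ref{def}) and (\ref{T}) then give
\[
\int_M\tE_{2n}=\Res\int_X\cL-\ka\Res\int_Y\partial_Nw\,,\qquad
\oint_\Sigma T_{2n-1}=\Res\int_Y\big(b+\ka\,\partial_Nw\big)\,,
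\]
and so
\begin{equation}
\int_M\tE_{2n}+\oint_\Sigma T_{2n-1}=\Res\int_X\cL+\Res\int_Yb\;\equiv\;I\,.
\label{I}
\end{equation}

We show that $I$ does not change when $g(z)$ and $f(x,z)$ are replaced by
$g(\lambda z)$ and $f(x,\lambda z)$, with $0\leq\lambda\leq1$. The estimates
$F=O(r^2)$ and $L=O(r)$ hold for all $\lambda$, since they used neither
(\ref{FG}) nor (\ref{min}). Pull back by the map
$x^\perp\mapsto x^\perp+\eta(x^\perp)f(x,\lambda z)$, where $\eta$ is a cutoff
equal to one near $\Sigma$. Then $X$ and $Y$ are fixed, and the metrics
satisfy $r^2G_\lambda=dr^2+g+O(r)$.

Identify the tangent bundles with the metrics $G_\lambda$ and $G_0$ by
isometries which preserve $TY$ and are the identity at $r=0$. One can take the
symmetric square root of $G_0^{-1}G_\lambda$, followed near $Y$ by a rotation
through an angle $O(r)$. These isometries carry frames adapted to $Y$ from
$\lambda=0$ to all $\lambda$. With $\delta=\partial_\lambda$ we then have
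$\delta\hat e=O(r)$ in norm.

In the bulk,
$\delta(\hat\Om_t^{\,n}\hat e)=\partial_t(t\hat\Om_t^{\,n})\,\delta\hat e
+n\hat\cD(\delta\hat\om\,\hat\Om_t^{\,n-1}\hat e)$. Therefore
\[
\delta(\cL\,\vol_G)=\epsilon(F^n\delta\hat e)+d\Theta\,,\qquad
\Theta=n\int_0^1dt\;\epsilon\big(\delta\hat\om\,\hat\Om_t^{\,n-1}\hat e\big)\,.
\]
Pulled back to $Y$, the forms become $\hat\om=\om-2\theta_NL$ and
$\hat\Om_t=A_{1,t}-2\theta_N\cD L$. So
$\Theta|_Y=-2n\int_0^1\epsilon(Z_{1,t}\,e)\,dt$, where $Z$ is built with
$K=L$. On the other hand, (\ref{var}) with $m=0$, integrated over the unit
square, gives
\[
\delta(b\,\vol_Y)=2n\int_0^1ds\;\epsilon\big(A_{s,1}^{n-1}L\,\delta e\big)
+2n\int_0^1dt\;\epsilon\big(Z_{1,t}\,e\big)+\mbox{exact form}\,.
\]
The terms with $Z$ cancel in the sum, and
\[
\delta I=\Res\int_X\epsilon(F^n\delta\hat e)
+2n\Res\int_Y\int_0^1ds\;\epsilon\big(A_{s,1}^{n-1}L\,\delta e\big)\,.
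\]
The first integrand has norm $O(r^{2n+1})$, while
$\vol_G\sim r^{-2n-1}dr\,d^{2n}x$. The Gauss equation gives
$A_{s,1}=F|_Y+(1-s^2)L^2=O(r^2)$, so the second integrand has norm
$O(r^{2n})$, while $\vol_Y\sim r^{-2n}dr\,d^{2n-1}x$. Both integrals converge
at $r=0$. Hence $\delta I=0$.

At $\lambda=0$ we have $G=dy^2+z^{-1}g$ and $F=\Om_0$. Thus
$\la F^\ell\ra=z^\ell E_{2\ell}(g)$, and only the term $\ell=n$ of (\ref{LF})
contributes to the residue. Likewise $Y=\Sigma\times(0,r_0]$ has
$\Om_Y+e^2=\Om_\Sigma$, and its extrinsic curvature is $r$ times that of
$\Sigma$ in $M$, which we call $L_\Sigma$. After this substitution, only the
term of (\ref{b}) without $e^2$ has order $r^{2n-1}$. We obtain
\begin{equation}
I=\int_ME_{2n}+2n\oint_\Sigma\int_0^1ds\;
\la(\Om_\Sigma-s^2L_\Sigma^2)^{n-1}L_\Sigma\ra=(4\pi)^n\,n!\;\chi(M)\,.
\label{Chern}
\end{equation}
The last equality is Chern's Gauss--Bonnet theorem \cite{Chern}, and $\chi(M)$
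is the Euler number.

\section{Theorems}

We can now state what has been proved. Throughout, $D=2n$ with $n\geq1$.
\vskip 3mm

{\bf Theorem 1.} \ For every metric, the local vector
\[
\chi^\mu_{2n}=[\,v\,\xi^\mu\,]_n
+\frac{(-4)^n(n!)^2}{2n}\,[\,v\,g^{\mu\nu}(z)\,\partial_\nu w\,]_{n-1}\,,
\]
with $\xi^\mu$, $g(z)$ and $w$ given by (\ref{xi}), (\ref{FG}) and
(\ref{rec}), satisfies (\ref{lin}) with $c=(-1)^n2n$. Moreover, at every point,
\[
E_{2n}+\na_\mu\chi^\mu_{2n}=2n\,Q+\sum_{\ell=2}^n\frac n\ell\,W_\ell\,,
\]
where $W_\ell$ are the conformal invariants (\ref{W}).
\vskip 3mm

{\bf Theorem 2.} \ The local Lagrangian (\ref{Lam}), taken at $m=0$, satisfies
\[
\frac1{\sqrt g}\,\frac{\delta}{\delta\si}\int\sqrt g\,\Lambda_{2n}
=\na_\mu\chi^\mu_{2n}\,.
\]
Consequently (\ref{Gam}) integrates the anomaly $aE_{2n}+W$.
\vskip 3mm

{\bf Theorem 3.} \ On every compact Riemannian manifold with smooth boundary,
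the local boundary density (\ref{T}) transforms linearly, according to
(\ref{linT}), with a conformal operator
$\Delta_{2n-1}=\partial_\perp^{2n-1}+\dots$. Together with $\tE_{2n}$ it gives
the Euler number,
\[
\int_M\Big(2n\,Q+\sum_{\ell=2}^n\frac n\ell\,W_\ell\Big)+\oint_\Sigma T_{2n-1}
=(4\pi)^n\,n!\;\chi(M)\,.
\]
\vskip 1mm

The derivation of (\ref{dec}) used the Einstein equations only to make the
$g_k$ local, to obtain (\ref{cov}) and to remove $W_1$. This has a further
consequence. Consider a $2n$-dimensional submanifold of a Riemannian manifold,
and its asymptotically minimal extension into the Poincar\'e space of that
manifold. Case, Graham and Kuo \cite{CGK} show that the metric induced on the
extension has the form (\ref{G}), with $g_1,\dots,g_n$ local tensors of the
immersion, and that conformal rescalings act on it by (\ref{cov}). Their
extrinsic $Q$-curvature is the quantity (\ref{Q}) for this metric. Therefore
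(\ref{dec}) applies without change.
\vskip 3mm

{\bf Corollary.} \ In every even dimension and every codimension, the
extrinsic $Q$-curvature satisfies
\[
2n\,Q=E_{2n}-\sum_{\ell=1}^n\frac n\ell\,W_\ell+\na_\mu\chi^\mu_{2n}\,.
\]
Here $E_{2n}$ is the intrinsic Euler density, the $W_\ell$ are conformal
invariants of the immersion, and $\chi^\mu_{2n}$ is a local tangent vector.
\vskip 3mm

This is the decomposition assumed in \cite{CGKTW}. The $W_\ell$ are, up to
normalization, the invariants of \cite{C2}, where the integrated formula was
proved for minimal submanifolds of Einstein spaces.

\section{Conclusions and discussions}

The second conjecture of \cite{FST} now has an explicit solution in all even
dimensions, together with the local term needed to integrate the Euler anomaly.
The formulas are explicit in the same sense as the holographic formula for $Q$
\cite{GJ}: each is a single Taylor coefficient of a closed expression, whose
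ingredients come from finite triangular recursions. In Theorems 1 and 2 the
new content is the formulas, since existence could be deduced from
\cite{Bra,Ale}. In Theorem~3 and the Corollary, existence itself is new for
$D\geq6$, as far as we know.

The vector $\chi^\mu_{2n}$ is not unique. For $D\geq8$, for example, one may
add to $\tE_{2n}$ the conformal invariants of \cite{C1} which are themselves
divergences. We have not decided whether the correction can always be written
as a double divergence, as in the six-dimensional ansatz of \cite{FST}. The
Corollary concerns the extrinsic $Q$-curvature only, and does not settle the
conjecture of \cite{CGKTW} for all conformally invariant integrals on
submanifolds. Extending the action (\ref{Gam}) to manifolds with boundary
would also require boundary operators of lower order, which we have not
constructed.

\section*{Appendix. \ Four and six dimensions, and the flat ball}

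Let $P_{\mu\nu}$ be the Schouten tensor, $J=R/(2D-2)$ its trace and
$P^2=P_{\mu\nu}P^{\mu\nu}$. Let $C^2$ be the square of the Weyl tensor
$C_{\mu\nu\alpha\beta}$, and
$C_{\alpha\beta\gamma}=\na_\alpha P_{\beta\gamma}-\na_\beta P_{\alpha\gamma}$
the Cotton tensor. Eq. (\ref{FG}) gives $g_1=-P$ and
$v=1-\frac12Jz+\frac18(J^2-P^2)z^2+\dots$.

In $D=4$ we have $\ka=-16$ and $\cL=64+O(z^2)$, so (\ref{rec}) gives
$w_1=-J/4$. The term $[v\xi^\mu]_2$ is proportional to the trace of the Cotton
tensor and vanishes. Hence
\[
\chi^\mu_4=16\,\na^\mu w_1=-\tfrac23\,\na^\mu R\,.
\]
In (\ref{Lam}), the terms $H$, $[vB]_2$ and $[v]_2$ are multiples of
$J^2-P^2=\frac18(E_4-C^2)$. The remaining term is $32w_1^2=R^2/18$, the
familiar generator of $-\frac23\Box R$. On a flat half-space, (\ref{DT}) gives
$\Delta_3=\partial_\perp\Box+2\Box_\Sigma\partial_\perp$, which is the
Chang--Qing operator up to a factor.

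In $D=6$ we have $\ka=384$ and $\cL=-2304-12\,C^2z^2+O(z^3)$. The recursion
(\ref{rec}) gives
\[
w_1=-\tfrac18J\,,\qquad
w_2=\tfrac1{32}J^2-\tfrac1{16}P^2-\tfrac1{64}\Box J+\tfrac1{256}C^2\,.
\]
Eq. (\ref{xi}) becomes $\xi^\mu=\la dx^\mu\dot\om\,K(6\Om-3K^2+e^2)\ra$.
Expand it around $K=-e$. The term with $e^3$ is proportional to the mixed
component of the Ricci tensor of $G$, and does not contribute at order $z^3$.
The other terms give
$[v\xi^\mu]_3=48\,C^{\mu\alpha\beta}P_{\alpha\beta}
-24\,C^{\mu\gamma\alpha\beta}C_{\alpha\beta\gamma}$. Altogether,
\begin{align*}
\chi^\mu_6={}&\na^\mu\Big(6\,\Box J-24J^2+24P^2-\tfrac32\,C^2\Big)
+48\,P^{\mu\nu}\na_\nu J\\
&+48\,C^{\mu\alpha\beta}P_{\alpha\beta}
-24\,C^{\mu\gamma\alpha\beta}C_{\alpha\beta\gamma}\,.
\end{align*}
The first term reproduces the $\frac35\Box^2R$ of \cite{FST,FS}.

Finally, we test Theorem~3 on the flat unit ball for arbitrary $n$. Here
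$\tE_{2n}=0$, $w=y$, and $Y$ is a totally geodesic hemisphere, so that $b=0$
and $\partial_Nw=r$. On $Y$ one has
$\Box_Yr^j=j(j-2n+1)\,r^j-j(j+1)\,r^{j+2}$. The $k$-th factor of $\Pi$
therefore sends $r^{2k-1}$ to $-\frac k{n-k}\,r^{2k+1}$, and
$T_{2n-1}=(-1)^{n-1}\ka=4^n(n!)^2/(2n)$. Multiplying by the area
$2\pi^n/(n-1)!$ of the unit sphere gives $(4\pi)^nn!$, as required.

\begin{thebibliography}{99}

\bibitem{Pol} A. M. Polyakov, Phys. Lett. B {\bf 103} (1981) 207.

\bibitem{Rie} R. J. Riegert, Phys. Lett. B {\bf 134} (1984) 56;
E. S. Fradkin and A. A. Tseytlin, Phys. Lett. B {\bf 134} (1984) 187.

\bibitem{FST} F. M. Ferreira, I. L. Shapiro and P. M. Teixeira,
Eur. Phys. J. Plus {\bf 131} (2016) 164.

\bibitem{Bra} T. P. Branson, Trans. Amer. Math. Soc. {\bf 347} (1995) 3671.

\bibitem{Ale} S. Alexakis, \emph{The Decomposition of Global Conformal
Invariants}, Ann. of Math. Studies {\bf 182} (Princeton, 2012).

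\bibitem{DS} S. Deser and A. Schwimmer, Phys. Lett. B {\bf 309} (1993) 279.

\bibitem{Ans} D. Anselmi, Nucl. Phys. B {\bf 567} (2000) 331.

\bibitem{FS} F. M. Ferreira and I. L. Shapiro, arXiv:1702.06892.

\bibitem{BR} N. Boulanger and D. Rovere, arXiv:2511.01368.

\bibitem{C1} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell and W. Yuan,
arXiv:2404.11319.

\bibitem{C2} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell and W. Yuan,
arXiv:2604.08372.

\bibitem{ABMO} G. Anastasiou, J. Bonifacio-Chavez, O. Miskovic and R. Olea,
arXiv:2603.29952.

\bibitem{CQ} S.-Y. A. Chang and J. Qing, J. Funct. Anal. {\bf 147} (1997) 327.

\bibitem{GW} A. R. Gover and A. Waldron, arXiv:1611.08345.

\bibitem{GP} A. R. Gover and L. J. Peterson, arXiv:1802.08366.

\bibitem{CL} J. S. Case and W. Luo, arXiv:1810.08027.

\bibitem{CGKTW} J. S. Case, C. R. Graham, T.-M. Kuo, A. J. Tyrrell and
A. Waldron, \emph{A Gauss--Bonnet formula for the renormalized area of minimal
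submanifolds of Poincar\'e--Einstein manifolds}, arXiv:2403.16710.

\bibitem{FGQ} C. Fefferman and C. R. Graham, Math. Res. Lett. {\bf 9} (2002) 139.

\bibitem{BST} M. Ba\~nados, A. Schwimmer and S. Theisen,
JHEP {\bf 0405} (2004) 039.

\bibitem{Cham} A. H. Chamseddine, Phys. Lett. B {\bf 233} (1989) 291.

\bibitem{CTZ} J. Cris\'ostomo, R. Troncoso and J. Zanelli,
Phys. Rev. D {\bf 62} (2000) 084013.

\bibitem{MOTZ} P. Mora, R. Olea, R. Troncoso and J. Zanelli,
JHEP {\bf 0406} (2004) 036.

\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The Ambient Metric},
Ann. of Math. Studies {\bf 178} (Princeton, 2012), Chapters 2--4.

\bibitem{GZ} C. R. Graham and M. Zworski, Invent. Math. {\bf 152} (2003) 89.

\bibitem{GJMS} C. R. Graham, R. Jenne, L. J. Mason and G. A. J. Sparling,
J. London Math. Soc. {\bf 46} (1992) 557.

\bibitem{GWi} C. R. Graham and E. Witten, Nucl. Phys. B {\bf 546} (1999) 52.

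\bibitem{Myers} R. C. Myers, Phys. Rev. D {\bf 36} (1987) 392.

\bibitem{Chern} S.-S. Chern, Ann. of Math. {\bf 46} (1945) 674.

\bibitem{CGK} J. S. Case, C. R. Graham and T.-M. Kuo,
Rev. Mat. Iberoam. {\bf 41} (2025) 1393.

\bibitem{GJ} C. R. Graham and A. Juhl, Adv. Math. {\bf 216} (2007) 841.

\end{thebibliography}

\end{document}
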